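\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{exam}[subsubsection]{Example}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calO{\mathcal{O}}
\newcommand{\mot}{\mathfrak{h}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\textup{CH}}
\newcommand{\NS}{\textup{NS}}
\newcommand{\upH}{\textup{H}}
\newcommand{\id}{\textup{id}}
\newcommand{\Ql}{\QQ_{\ell}}
\newcommand{\kbar}{\overline{k}}

\title[Chow's lemma and good reduction]{Motives of projective covers and the failure of Chow's lemma with good reduction}
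\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Chow's lemma and resolution of singularities, a smooth complete variety in characteristic zero is the image of a smooth projective variety. We show that the projective variety cannot always be chosen to have good reduction when the given variety does, even if its dimension is unrestricted and the base field may be enlarged. Our counterexamples are schemes that are smooth and proper over $\ZZ$, and their cohomology is of Tate type. More precisely, let $V$ be the spectrum of a number field, or a curve over $\QQ$ with a rational point. We construct a smooth proper $\ZZ$-scheme $X$ such that a Tate twist of the Chow motive of $V$ is a direct summand of the motive of every smooth projective variety that maps onto $X_{\QQ}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Projective covers and good reduction}\label{ss:question}
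We begin by naming the objects to be studied.

\begin{defn}
Let $X$ be a smooth, complete, geometrically connected variety over a field $k$. A {\em projective cover} of $X$ is a smooth, projective, connected $k$-variety $Y$ together with a surjective morphism $Y\to X$. We allow $\dim Y>\dim X$.
\end{defn}

In characteristic zero, Chow's lemma \cite[5.6.1]{EGA} and Hironaka's theorem \cite{Hir} provide a projective cover that is birational to $X$. Over any perfect field, de Jong's theorem \cite{dJ} provides a generically finite one. This is the usual way to extend cohomological statements from projective varieties to complete ones.

Now let $K$ be the fraction field of a discrete valuation ring $\calO$. A smooth complete $K$-variety has {\em good reduction} if it is the generic fiber of a smooth proper $\calO$-scheme. To use the same method over $\calO$, one needs a positive answer to one of the following questions. Suppose that $X$ has good reduction.
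\begin{enumerate}
\item\label{q1} Does $X$ have a projective cover with good reduction?
\item\label{q2} Does it at least have one after a finite extension of $K$?
\end{enumerate}
These are weak forms of an integral Chow lemma: the model of $Y$ need not be projective, and the morphism $Y\to X$ need not extend to the models. Smooth complete curves and surfaces are projective, so the questions begin in dimension three.

\subsection{Counterexamples over $\ZZ$}
The answer to both questions is no, even for varieties with good reduction at every prime. We say that a smooth complete variety has {\em Tate cohomology} if its $\ell$-adic cohomology vanishes in odd degrees and is a sum of copies of $\Ql(-j)$, as a Galois module, in each degree $2j$.

\begin{theorem}[proved in \S\ref{ss:pf Z}]\label{th:Z}
Let $N\geq2$ be an integer. There are smooth proper $\ZZ$-schemes $X$ and $X'$, of relative dimensions $3$ and $4$, whose fibers are rational varieties with Tate cohomology, and which have the following properties for all primes $p\mid N$ and $\ell\neq p$.
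\begin{enumerate}
\item For every projective cover $Y$ of $X_{\QQ_{p}}$, the inertia group acts nontrivially on $\upH^{2}(Y,\Ql)$.
\item For every finite extension $K'/\QQ_{p}$ and every projective cover $Y$ of $X'_{K'}$, the inertia group acts on $\upH^{3}(Y,\Ql)$ with infinite image.
\end{enumerate}
In particular, none of these covers has good reduction.
\end{theorem}

The same phenomenon occurs for complex families; see Corollary \ref{c:complex}.

\subsection{General form of the result}
The ramification in Theorem \ref{th:Z} comes from a motive that does not occur in the variety itself but occurs in all of its projective covers. This motive can be prescribed. We write $\mot(V)$ for the Chow motive of $V$ with rational coefficients.

\begin{theorem}[proved in \S\ref{ss:pf main}]\label{th:main}
Let $R$ be a noetherian domain whose fraction field $K$ has characteristic zero. Let $V$ be either the spectrum of a finite extension of $K$, or a smooth projective geometrically connected curve over $K$ with a $K$-point. Then there is a smooth proper $R$-scheme $X$ of relative dimension $\dim V+3$ with the following properties.
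\begin{enumerate}
\item The fibers of $X$ are rational varieties with Tate cohomology.
\item For every field extension $K'/K$ and every projective cover $Y$ of $X_{K'}$, the motive $\mot(V_{K'})(-1)$ is a direct summand of $\mot(Y)$.
\end{enumerate}
\end{theorem}

The proof has three ingredients.

The first is a version in families of Hironaka's non-projective threefold (\S\ref{s:constr}). To a scheme $B$ with two disjoint divisors $D_{0},D_{1}$ we attach a smooth proper family of rational surfaces $X\to B$. The fibers over $D_{0}$ and over $D_{1}$ contain $(-2)$-curves with opposite numerical classes. The morphism $X\to B$ is smooth however singular the $D_{i}$ are, so the bad reduction of the divisors does not affect $X$.

The second is that every projective cover of $X$ contains the motive of one of the two divisors (Theorem \ref{th:dichotomy}). Projectivity forces the cover to have a divisor lying over one of the two families of $(-2)$-curves. The Hodge index theorem then shows that this divisor splits off a motive.

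The third is the construction of a smooth $R$-scheme $B$ with two disjoint divisors, each having a component that maps onto $V$ (\S\ref{s:divisors}).

\subsection{Earlier work}
Blowing up two subvarieties in different orders at different places is Hironaka's idea; see \cite[Appendix B, Example 3.4.1]{Har}. In our family of surfaces, exchanging the order is Atiyah's flop \cite{At}. The splitting in Proposition \ref{p:split} goes back to Mumford's negativity theorem \cite{Mum}. For resolutions of threefolds it is contained in the work of de Cataldo and Migliorini \cite{dCM}, and we use the same kind of intersection form.

It is known from the work of Matsumoto \cite{Mat} and Liedtke and Matsumoto \cite{LM} on K3 surfaces that a good theory of reduction has to allow non-projective models. There the generic fiber is itself projective, so the questions of \S\ref{ss:question} do not arise. There are also many varieties whose bad reduction is not detected by their cohomology; see Voisin \cite{Voi}, Dalawat \cite{Dal}, and Lunardon and Nicaise \cite{LN}. Those results concern a given variety or its birational models, rather than all of its covers.

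The closest statement known to us that excludes all covers at once is van Dobben de Bruyn's \cite{vD}. He constructs a surface in characteristic $p$ that is not dominated by any smooth proper variety lifting to characteristic zero. There the surface itself fails to lift. Here the given variety has good reduction, and the only obstacle is the projectivity of the cover. We know of no earlier answer to either question in \S\ref{ss:question}. For background on smooth proper schemes over $\ZZ$, see \cite{BMP}.

\subsection{Remaining questions}
Dimension three is optimal for \S\ref{ss:question}\eqref{q1}. For \S\ref{ss:question}\eqref{q2} our examples have dimension four, and we do not decide the case of threefolds. Our examples are rational, so they say nothing about the variant in which $Y\to X$ is only a dominant rational map. Finally, Theorem \ref{th:dichotomy} holds in all dimensions, but we do not know whether Theorem \ref{th:main} extends to arbitrary $V$ of dimension at least two.

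\subsection{Convention}
All schemes are noetherian. The $\ell$-adic cohomology of a variety is taken over an algebraic closure of the base field, and $\ell$ is always invertible in that field.

Chow groups have rational coefficients and motives are contravariant. Thus, for smooth projective $V$ and $Y$ of pure dimensions $d$ and $m$,
\begin{align*}
\operatorname{Hom}(\mot(V)(-1),\mot(Y))&=\CH^{d+1}(V\times Y),\\
\operatorname{Hom}(\mot(Y),\mot(V)(-1))&=\CH^{m-1}(Y\times V).
\end{align*}
If $\mot(V)(-1)$ is a direct summand of $\mot(Y)$, then $\upH^{i}(V,\Ql)(-1)$ is a direct summand of the Galois module $\upH^{i+2}(Y,\Ql)$ for every $i$.

\section{A family of rational surfaces}\label{s:constr}
This section contains the construction of the family (\S\ref{ss:gluing}) and the two facts about it that are used later: a numerical relation between its $(-2)$-curves (\S\ref{ss:curves}) and a description of its cohomology (\S\ref{ss:coho}).

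\subsection{The construction}\label{ss:gluing}
Let $B$ be a scheme with two disjoint effective Cartier divisors $D_{0}$ and $D_{1}$. Put $L=\calO_{B}(D_{0}+D_{1})$ and let $g$ be its canonical section. Let $P\to B$ be the $\PP^{2}$-bundle that compactifies the total space of $L\oplus\calO_{B}$. It has two sections
\begin{equation*}
c_{0}=(0,0),\qquad c_{1}=(g,0),
\end{equation*}
whose equalizer is the divisor $D_{0}+D_{1}$.

Recall that if a smooth projective $B$-scheme is blown up along a section, the result is again smooth and projective over $B$, and its formation commutes with base change.

For $i\in\{0,1\}$, let $P_{i}\to P$ be the blow-up along $c_{i}$. The ideal of $c_{i}(B)$ pulls back under $c_{1-i}$ to the invertible ideal $\calO_{B}(-D_{0}-D_{1})$. Hence $c_{1-i}$ lifts uniquely to a section of $P_{i}\to B$. Let $X_{i}\to P_{i}$ be the blow-up along the lifted section. Over $B-D_{0}-D_{1}$, both $X_{0}$ and $X_{1}$ are the blow-up of $P$ along the two disjoint sections $c_{0}$ and $c_{1}$, so they are canonically isomorphic there.

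\begin{defn}
Let $X=X(B;D_{0},D_{1})$ be the scheme obtained by gluing $X_{0}|_{B-D_{1}}$ and $X_{1}|_{B-D_{0}}$ along this isomorphism. Let $\beta:X\to P$ be the natural morphism.
\end{defn}

The open sets $B-D_{1}$ and $B-D_{0}$ cover $B$, and smoothness and properness are local on the base. Hence $X\to B$ is smooth and proper. Each fiber is a plane blown up twice. Over $D_{i}$ the second center lies on the first exceptional curve, and $c_{i}$ is the section that is blown up first. The construction commutes with flat base change on $B$.

\subsubsection{Exceptional divisors}
On $X_{i}$, let $E_{i}$ be the pullback of the exceptional divisor of $P_{i}\to P$, and let $E_{1-i}$ be the exceptional divisor of $X_{i}\to P_{i}$. Over $B-D_{0}-D_{1}$ we have $E_{j}=\beta^{-1}(c_{j}(B))$ on both $X_{0}$ and $X_{1}$. So these divisors glue to effective Cartier divisors $E_{0},E_{1}$ on $X$. They restrict to Cartier divisors on all fibers, and are therefore flat over $B$.

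\subsection{The $(-2)$-curves}\label{ss:curves}
Here $B$ is a smooth projective connected variety over an algebraically closed field. For a closed point $b\in D_{i}$, let $C_{b}\subset X_{b}$ be the strict transform of the first exceptional curve. It is a smooth rational curve, and
\begin{equation}\label{eq:fiber}
(E_{i})_{b}=C_{b}+(E_{1-i})_{b}
\end{equation}
as divisors on $X_{b}$.

\begin{lemma}\label{l:opposite}
Let $b_{0}\in D_{0}$ and $b_{1}\in D_{1}$ be closed points. For every divisor $M$ on $X$ we have
\begin{equation*}
M\cdot C_{b_{0}}+M\cdot C_{b_{1}}=0.
\end{equation*}
\end{lemma}
\begin{proof}
Since $E_{j}$ is flat and proper over the connected scheme $B$, the degree $e_{j}$ of $\calO_{X}(M)$ on $(E_{j})_{b}$ does not depend on $b$. By \eqref{eq:fiber}, $M\cdot C_{b_{0}}=e_{0}-e_{1}$ and $M\cdot C_{b_{1}}=e_{1}-e_{0}$.
\end{proof}

\begin{lemma}\label{l:Sigma}
Let $Z$ be an irreducible component of $D_{i}$, with its reduced structure. The curves $C_{b}$ for $b\in Z$ sweep out an irreducible closed subset $\Sigma_{Z}\subset X$ of codimension two, and $\beta(\Sigma_{Z})=c_{0}(Z)$.
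\end{lemma}
\begin{proof}
The exceptional divisor of $P_{i}|_{Z}\to P|_{Z}$ is a $\PP^{1}$-bundle over $Z$. The center of the second blow-up is a section of this bundle, hence a Cartier divisor on it. So the strict transform $\Sigma_{Z}$ of the bundle in $X|_{Z}$ is isomorphic to the bundle, and its fibers are the curves $C_{b}$. Its dimension is $\dim B=\dim X-2$. Finally $\beta$ contracts $C_{b}$ to the point $c_{0}(b)=c_{1}(b)$.
\end{proof}

\subsection{Cohomology}\label{ss:coho}
\begin{lemma}\label{l:Tate}
Suppose that $B$ is smooth and projective over a ring $R$, and that its fibers are rational varieties with Tate cohomology. Then $X$ is smooth and proper over $R$, and its fibers are also rational varieties with Tate cohomology.
\end{lemma}
\begin{proof}
The first assertion holds because $X\to B$ is smooth and proper. Let $s\in\Spec R$. The fiber $X_{s}$ is birational to $P_{s}$, which is a Zariski locally trivial $\PP^{2}$-bundle over $B_{s}$, so it is rational. Let $\xi$ be the first Chern class of $\beta^{*}\calO_{P}(1)$. The classes $1,\xi,[E_{0}],[E_{1}],\xi^{2}$ restrict to a basis of the cohomology of every geometric fiber of $X\to B$. The Leray--Hirsch theorem gives a Galois-equivariant isomorphism
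\begin{equation*}
\upH^{j}(X_{s},\Ql)\cong\upH^{j}(B_{s},\Ql)\oplus\upH^{j-2}(B_{s},\Ql)(-1)^{\oplus3}\oplus\upH^{j-4}(B_{s},\Ql)(-2).\qedhere
\end{equation*}
\end{proof}

\section{The motive of a projective cover}\label{s:cover}
Our aim in this section is the following theorem. We first find a divisor on the cover (\S\ref{ss:divisor}) and then show that such a divisor splits off a motive (\S\ref{ss:split}).

\subsection{Statement}
\begin{theorem}[proved in \S\ref{ss:pf dichotomy}]\label{th:dichotomy}
Let $B$ be a smooth projective geometrically connected variety over a field $k$ of characteristic zero, and let $D_{0},D_{1}$ be disjoint effective divisors on $B$. For $i=0,1$, let $Z_{i}$ be a reduced union of irreducible components of $D_{i}$ whose normalization $V_{i}$ is smooth. Then for every projective cover $Y$ of $X(B;D_{0},D_{1})$, at least one of $\mot(V_{0})(-1)$ and $\mot(V_{1})(-1)$ is a direct summand of $\mot(Y)$.
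\end{theorem}

\subsection{A divisor over the $(-2)$-curves}\label{ss:divisor}
In this subsection the base field is algebraically closed.

\begin{lemma}\label{l:positive}
Let $X$ be a smooth complete connected variety of dimension $n\geq2$, and let $f:Y\to X$ be a projective cover with $\dim Y=n+r$. Let $C_{0},C_{1}\subset X$ be irreducible complete curves. Suppose that each $C_{i}$ contains a closed point $x_{i}$ with $\dim f^{-1}(x_{i})\leq r$. Then there is a divisor $M$ on $X$ with $M\cdot C_{0}>0$ and $M\cdot C_{1}>0$.
\end{lemma}
\begin{proof}
Embed $Y$ in a projective space, and let $Y'$ be its intersection with a general linear subspace of codimension $r$. By Bertini's theorem $Y'$ is irreducible of dimension $n$. It meets each $f^{-1}(x_{i})$ in a finite set. Every fiber of $f$ has dimension at least $r$ and therefore meets $Y'$. Thus $Y'\to X$ is surjective, and so generically finite. Let $Y''\subsetneq Y'$ be the closed set of points at which it is not quasi-finite.

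Choose a hyperplane that contains no irreducible component of $Y''$ and no point of $Y'\cap f^{-1}(\{x_{0},x_{1}\})$. Let $T$ be its intersection with $Y'$. Every component of $T$ has dimension $n-1$ and is not contained in $Y''$. Hence $M=f(T)$ is closed of pure codimension one, and we regard it as a reduced Cartier divisor on the smooth variety $X$.

Since $x_{i}\notin M$, the divisor $M$ does not contain $C_{i}$. On the other hand, the projective set $Y'\cap f^{-1}(C_{i})$ maps onto $C_{i}$, so it has positive dimension and meets $T$. Thus $M$ meets $C_{i}$, and $M\cdot C_{i}>0$.
\end{proof}

\begin{cor}\label{c:divisor}
Let $B$ be smooth, projective and connected, and let $f:Y\to X(B;D_{0},D_{1})$ be a projective cover. Let $Z_{0}$ and $Z_{1}$ be irreducible components of $D_{0}$ and $D_{1}$ respectively. Then for some $i\in\{0,1\}$ there is a prime divisor $W\subset Y$ with $\beta(f(W))=c_{0}(Z_{i})$.
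\end{cor}
\begin{proof}
By Lemma \ref{l:Sigma} it is enough to find $i$ and $W$ with $f(W)=\Sigma_{Z_{i}}$. Suppose there are none, and write $\dim X=n$ and $\dim Y=n+r$. Then for both values of $i$, every component of $f^{-1}(\Sigma_{Z_{i}})$ that dominates $\Sigma_{Z_{i}}$ has dimension at most $n+r-2$. Since $\dim\Sigma_{Z_{i}}=n-2$, a general point $x_{i}\in\Sigma_{Z_{i}}$ satisfies $\dim f^{-1}(x_{i})\leq r$. It lies on a curve $C_{b_{i}}$ with $b_{i}\in Z_{i}$. Lemma \ref{l:positive} gives a divisor of positive degree on both $C_{b_{0}}$ and $C_{b_{1}}$, which contradicts Lemma \ref{l:opposite}.
\end{proof}

\subsection{Contracted divisors and direct summands}\label{ss:split}
Let $k$ be a field of characteristic zero. Let $Y$ be a smooth projective connected $k$-variety of dimension $m$, and let $\varphi:Y\to P$ be a morphism to a projective variety. Fix an ample divisor $H$ on $Y$ and an ample divisor $A$ on $P$. We also write $A$ for its pullbacks.

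\begin{lemma}\label{l:negative}
Let $W\subset Y$ be a prime divisor, put $d=\dim\varphi(W)$, and suppose that $d\leq\dim\varphi(Y)-2$. Then
\begin{equation*}
W^{2}\cdot H^{m-d-2}\cdot A^{d}<0.
\end{equation*}
\end{lemma}
\begin{proof}
The Galois group permutes the connected components of $Y_{\kbar}$ transitively. Let $Y'$ be one of them, and let $W'=W_{\kbar}\cap Y'$. Then $\dim\varphi(Y')\geq d+2$, and $W'$ is a nonzero effective divisor all of whose components have image of dimension $d$. Consider the symmetric bilinear form
\begin{equation*}
q(M,M')=M\cdot M'\cdot H^{m-d-2}\cdot A^{d}
\end{equation*}
on $\NS(Y')\otimes\RR$. It is enough to show that $q(W',W')<0$.

If $A$ is replaced by the ample class $A+\epsilon H$ with $\epsilon>0$ rational, the resulting form has at most one positive eigenvalue. This is the Hodge index theorem on a complete intersection surface. Letting $\epsilon$ tend to $0$, we see that the same holds for $q$. The dimensions of the images give
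\begin{equation*}
q(A,A)>0,\qquad q(A,W')=0,\qquad q(H,W')>0.
\end{equation*}
By the first inequality, $q$ is negative semidefinite on $A^{\perp}$. An isotropic vector in $A^{\perp}$ is therefore orthogonal to all of $A^{\perp}$, as well as to $A$, and so lies in the radical of $q$. The class $W'$ lies in $A^{\perp}$, and by the last inequality it is not in the radical. Hence $q(W',W')<0$.
\end{proof}

\begin{prop}\label{p:split}
Let $W_{1},\dots,W_{s}$ be prime divisors on $Y$. Suppose that their images $\varphi(W_{j})$ are distinct, have the same dimension $d\leq\dim\varphi(Y)-2$, and have smooth normalizations $U_{j}$. Then $\bigoplus_{j}\mot(U_{j})(-1)$ is a direct summand of $\mot(Y)$.
\end{prop}
\begin{proof}
Let $\Gamma_{j}\subset U_{j}\times Y$ be the closure of the graph of the rational map $W_{j}\dashrightarrow U_{j}$ induced by $\varphi$. It maps birationally onto $W_{j}$ and is contained in $U_{j}\times_{P}Y$. Define
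\begin{align*}
\alpha_{j}&=[\Gamma_{j}]\in\CH^{d+1}(U_{j}\times Y),\\
\gamma_{j}&=H^{m-d-2}\cdot[{}^{t}\Gamma_{j}]\in\CH^{m-1}(Y\times U_{j}).
\end{align*}
These are morphisms $\alpha_{j}:\mot(U_{j})(-1)\to\mot(Y)$ and $\gamma_{j}:\mot(Y)\to\mot(U_{j})(-1)$.

On the smooth variety $U_{j}\times Y\times U_{j'}$, the product of two cycles is represented by a cycle on the intersection of their supports \cite[\S8.1]{Ful}. Therefore $\gamma_{j'}\circ\alpha_{j}$ is represented by a $d$-dimensional cycle supported on $U_{j}\times_{P}U_{j'}$. This scheme is finite over $\varphi(W_{j})\cap\varphi(W_{j'})$. If $j\neq j'$, it has dimension less than $d$, and so $\gamma_{j'}\circ\alpha_{j}=0$. If $j=j'$, its only $d$-dimensional component is the diagonal, because $U_{j}\to\varphi(W_{j})$ is finite and birational. Hence
\begin{equation*}
\gamma_{j}\circ\alpha_{j}=\kappa_{j}\cdot\id
\end{equation*}
for some $\kappa_{j}\in\QQ$.

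To find $\kappa_{j}$, apply both sides to the fundamental class $[U_{j}]$. Since $\alpha_{j}$ sends it to $[W_{j}]$, we obtain
\begin{equation*}
\kappa_{j}[U_{j}]=\textup{pr}_{U_{j},*}\bigl(W_{j}\cdot H^{m-d-2}\cdot[\Gamma_{j}]\bigr).
\end{equation*}
The pullbacks of $A$ to $\Gamma_{j}$ through $U_{j}$ and through $Y$ agree. Multiplying by $A^{d}$ and using the projection formula gives
\begin{equation*}
\kappa_{j}\,\bigl(A^{d}\cdot\varphi(W_{j})\bigr)=W_{j}^{2}\cdot H^{m-d-2}\cdot A^{d}.
\end{equation*}
By Lemma \ref{l:negative}, $\kappa_{j}\neq0$. Thus $(\kappa_{j}^{-1}\gamma_{j})_{j}$ is a left inverse of $(\alpha_{j})_{j}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:dichotomy}}\label{ss:pf dichotomy}
Let $f:Y\to X=X(B;D_{0},D_{1})$ be a projective cover, and put $\varphi=\beta\circ f:Y\to P$. Call an irreducible component $Z$ of $Z_{0,\kbar}$ or $Z_{1,\kbar}$ {\em covered} if $c_{0}(Z)$ is the image under $\varphi$ of a prime divisor of $Y_{\kbar}$.

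Some connected component of $Y_{\kbar}$ is a projective cover of $X_{\kbar}$. By Corollary \ref{c:divisor}, $Z_{0,\kbar}$ and $Z_{1,\kbar}$ cannot both have a component that is not covered. So there is an $i$ such that all components of $Z_{i,\kbar}$ are covered.

Take the images in $Y$ of the corresponding divisors. For each irreducible component $Z$ of $Z_{i}$ over $k$, this gives a prime divisor of $Y$ that maps onto $c_{0}(Z)\cong Z$. These images have dimension $\dim B-1$, whereas $\varphi(Y)=P$ has dimension $\dim B+2$. Their normalizations are the connected components of $V_{i}$. By Proposition \ref{p:split}, $\mot(V_{i})(-1)$ is a direct summand of $\mot(Y)$. \qed

\begin{exam}\label{ex:small}
Take $B=\PP^{1}_{\ZZ}$, and let $D_{0}$ and $D_{1}$ be defined by $x^{2}+1$ and $x^{2}+x+1$. These polynomials have resultant $1$, so the divisors are disjoint, and $X$ is a smooth proper threefold over $\ZZ$. For every projective cover $Y$ of $X_{\QQ}$, the Galois module $\upH^{2}(Y,\Ql)(1)$ contains the quadratic character of $\QQ(\sqrt{-1})$ or that of $\QQ(\sqrt{-3})$. Hence $Y$ has bad reduction at $2$ or at $3$.
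\end{exam}

\section{Disjoint divisors with prescribed motive}\label{s:divisors}
To pass from Theorem \ref{th:dichotomy} to Theorem \ref{th:main}, we need both divisors to carry the motive of $V$ and to remain disjoint over all of $\Spec R$. We arrange this for points in \S\ref{ss:points} and for curves in \S\ref{ss:curve case}. Throughout, $R$, $K$ and $V$ are as in Theorem \ref{th:main}.

\subsection{Statement}
\begin{prop}\label{p:divisors}
There exist a smooth projective $R$-scheme $B$ of relative dimension $\dim V+1$, and disjoint effective Cartier divisors $D_{0},D_{1}$ on $B$, with the following properties.
\begin{enumerate}
\item The fibers of $B$ are rational varieties with Tate cohomology.
\item Each $D_{i,K}$ has an irreducible component $Z_{i}$ whose normalization $V_{i}$ admits a finite surjective $K$-morphism to $V$.
\end{enumerate}
\end{prop}

\subsection{The case $\dim V=0$}\label{ss:points}
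Write $V=\Spec K(\theta)$ with $\theta\neq0$. After multiplying $\theta$ by a suitable nonzero element of $R$, we may assume that its monic minimal polynomial $F$ lies in $R[x]$. Put $\lambda=F(0)\neq0$ and
\begin{equation*}
G(x)=\lambda^{-1}F(\lambda x).
\end{equation*}
Then $G\in R[x]$ and $G(0)=1$.

Let $B=\PP^{1}_{R}$, and let $D_{0}$ and $D_{1}$ be defined by the homogenizations of $F(x)$ and $G(F(x))$. Since $F$ is monic, $D_{0}$ is contained in $\AA^{1}_{R}$. Since $G(F(x))\equiv1\bmod F$, the two divisors are disjoint. We have $D_{0,K}=V$. The residue field of any point of $D_{1,K}$ contains a root of $F$, namely the value of $\lambda F(x)$, so that point maps onto $V$. This proves Proposition \ref{p:divisors} in this case.

\subsection{The case $\dim V=1$}\label{ss:curve case}
We use the same substitution in the affine plane. The two curves then meet at infinity, where we separate them by blowing up.

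\subsubsection{The first curve}
Let $\infty\in V(K)$. By Riemann--Roch there are functions $x,y$ on $V$, regular away from $\infty$, whose pole orders $a,b\geq2$ are coprime. The degree of $K(V)$ over $K(x,y)$ divides both $a$ and $b$, so $K(V)=K(x,y)$.

Let $F$ be the minimal polynomial of $y$ over $K(x)$. It is monic of degree $a$ and has coefficients in $K[x]$. Since $\infty$ is the only place above the pole of $x$, all roots of $F$ have the same valuation there. So the coefficient of $y^{j}$ has degree at most $b(a-j)/a$, with equality for $j=0$. As $a$ and $b$ are coprime, this gives the classical Weierstrass form
\begin{equation}\label{eq:F}
F=y^{a}-cx^{b}+\sum_{ai+bj<ab}c_{ij}x^{i}y^{j},\qquad c\in K^{\times}.
\end{equation}
Using coprimality again, we multiply $x$ and $y$ by suitable powers of $c$ to make $c=1$. Replacing $(x,y)$ by $(\mu^{a}x,\mu^{b}y)$ then multiplies $c_{ij}$ by $\mu^{ab-ai-bj}$. So we may also assume that $F\in R[x,y]$.

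\subsubsection{The second curve}\label{sss:second}
Choose $(x_{0},y_{0})\in R^{2}$ with $\lambda=F(x_{0},y_{0})\neq0$, and put
\begin{equation*}
G(x,y)=\lambda^{-1}F(x_{0}+\lambda x,\,y_{0}+\lambda y).
\end{equation*}
Then $G\in R[x,y]$ and $G(0,0)=1$, and over $K$ the curve $\{G=0\}$ is birational to $V$. Let $\tau:\AA^{2}\to\AA^{2}$ be the map $(x,y)\mapsto(xF(x,y),F(x,y))$, and put $F^{\sharp}=G\circ\tau$. Then
\begin{equation}\label{eq:sharp}
F^{\sharp}=1+FQ\qquad\text{for some }Q\in R[x,y].
\end{equation}

Because $F$ is monic in $y$, the image of $\tau$ contains every $\overline{K}$-point whose second coordinate is nonzero. The irreducible curve $\{G=0\}$ misses the origin, so it is not the line $\{y=0\}$. Therefore some irreducible component of the curve $\{F^{\sharp}=0\}\subset\AA^{2}_{K}$ dominates $\{G=0\}$. The smooth projective model of this component maps onto $V$.

\subsubsection{A toric compactification}
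Let $\Delta$ be the triangle with vertices $(0,0)$, $(b,0)$ and $(0,a)$. Its normal fan has rays generated by $(1,0)$, $(0,1)$ and $v=(-a,-b)$. Subdivide the two cones that contain $v$ so as to obtain a smooth fan. Let $B'$ be the corresponding smooth projective toric surface over $R$. It contains $\AA^{2}_{R}$ as an open subscheme. The triangle defines a line bundle $L_{\Delta}$ on $B'$, and the sections of $L_{\Delta}^{n}$ are the polynomials with exponents in $n\Delta$.

Choose $n$ so large that the exponents of $Q$ lie in $(n-1)\Delta$. Let $D'_{0}$ be the zero scheme of $F$ as a section of $L_{\Delta}$, and let $D'_{1}$ be that of $F^{\sharp}$ as a section of $L_{\Delta}^{n}$. These are effective Cartier divisors, since $B'$ is integral.

\begin{lemma}\label{l:infinity}
There is a section $\sigma\in D'_{0}(R)$, disjoint from $\AA^{2}_{R}$, such that $D'_{0}$ is smooth over $R$ along $\sigma$ and $D'_{1}|_{D'_{0}}=abn\cdot\sigma$.
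\end{lemma}
\begin{proof}
By \eqref{eq:sharp} the two divisors do not meet in $\AA^{2}_{R}$. On a torus orbit, the section $F$ restricts to the sum of its terms that lie on the corresponding face of $\Delta$. For the orbits outside $\AA^{2}_{R}$, other than the orbit of the ray $v$, this face is the vertex $(b,0)$ or the vertex $(0,a)$. The coefficient of $F$ there is $\pm1$, so $D'_{0}$ misses these orbits.

The affine chart of the ray $v$ is $\Spec R[z^{\pm1},s]$, where $z=y^{a}x^{-b}$ and $s$ is a monomial that vanishes to order one along the orbit. The monomial $x^{i}y^{j}$ has order $-ai-bj$ along the orbit, and $x^{b}$ generates $L_{\Delta}$ on the chart. By \eqref{eq:F} with $c=1$, the local equation of $D'_{0}$ satisfies
\begin{equation*}
x^{-b}F\equiv z-1\bmod s.
\end{equation*}
Thus $D'_{0}$ meets the boundary in the section $\sigma=\{z=1,\,s=0\}$. It is smooth along $\sigma$, and $s$ generates the ideal of $\sigma$ in $D'_{0}$. By \eqref{eq:sharp}, the local equation of $D'_{1}$ is
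\begin{equation*}
x^{-bn}F^{\sharp}=x^{-bn}+(x^{-b}F)\,(x^{-b(n-1)}Q),
\end{equation*}
and the last factor is regular on the chart. On $D'_{0}$ this restricts to $x^{-bn}$, which is $s^{abn}$ times a power of $z$.
\end{proof}

\subsubsection{Separating the divisors}
Suppose we have a smooth projective surface over $R$ with effective Cartier divisors $D'_{0},D'_{1}$, such that $D'_{0}$ is smooth along a section $\sigma$ and $D'_{1}|_{D'_{0}}=e\sigma$ with $e\geq1$. Let $\pi$ be the blow-up along $\sigma$, with exceptional divisor $E$. The new surface is smooth and projective over $R$. Both divisors contain $\sigma$, so the Cartier divisors
\begin{equation*}
D''_{i}=\pi^{*}D'_{i}-E
\end{equation*}
are effective. As $D'_{0}$ is smooth along $\sigma$, the divisor $D''_{0}$ is its strict transform. It maps isomorphically onto $D'_{0}$, and under this isomorphism $E|_{D''_{0}}=\sigma$. Hence $D''_{1}|_{D''_{0}}=(e-1)\sigma$.

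Start from Lemma \ref{l:infinity} and perform this step $abn$ times. We obtain a smooth projective surface $B$ over $R$ with disjoint effective Cartier divisors $D_{0}$ and $D_{1}$. Each fiber of $B$ is a split toric surface blown up successively at rational points, so it is rational and has Tate cohomology. All centers lie outside $\AA^{2}_{R}$. We may therefore take $Z_{0}$ to be the closure of $\{F=0\}$ in $B_{K}$, and $Z_{1}$ to be the closure of the component found in \S\ref{sss:second}. This completes the proof of Proposition \ref{p:divisors}. \qed

\subsection{Proof of Theorem \ref{th:main}}\label{ss:pf main}
Take $B$, $D_{i}$, $Z_{i}$ and $V_{i}$ from Proposition \ref{p:divisors}, and let $X=X(B;D_{0},D_{1})$. By Lemma \ref{l:Tate}, $X$ is smooth and proper over $R$ and satisfies (1). Its relative dimension is $\dim V+3$.

Let $K'/K$ be a field extension. Then $X_{K'}=X(B_{K'};D_{0,K'},D_{1,K'})$. Since the characteristic is zero, $Z_{i,K'}$ is a reduced union of components of $D_{i,K'}$, and its normalization is the smooth scheme $V_{i,K'}$. Let $Y$ be a projective cover of $X_{K'}$. By Theorem \ref{th:dichotomy}, $\mot(V_{i,K'})(-1)$ is a direct summand of $\mot(Y)$ for some $i$. Pullback followed by pushforward along $V_{i}\to V$ is multiplication by the degree, so $\mot(V)$ is a direct summand of $\mot(V_{i})$. This proves (2). \qed

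\subsection{Proof of Theorem \ref{th:Z}}\label{ss:pf Z}
We apply Theorem \ref{th:main} twice with $R=\ZZ$.

For (1), let $N_{0}$ be the product of the primes dividing $N$, and take $V=\Spec\QQ(\sqrt{N_{0}})$. This field is ramified at every $p\mid N$. So the inertia group at $p$ acts nontrivially on $\upH^{0}(V,\Ql)(-1)$, which is a direct summand of $\upH^{2}(Y,\Ql)$.

For (2), let $V$ be the elliptic curve
\begin{equation*}
y^{2}+xy=x^{3}+N,\qquad j=-\frac{1}{N(1+432N)}.
\end{equation*}
Its $j$-invariant is not integral at any $p\mid N$, so it does not have potentially good reduction there. By the N\'eron--Ogg--Shafarevich criterion \cite{ST}, the inertia group of every finite extension of $\QQ_{p}$ acts with infinite image on $\upH^{1}(V,\Ql)(-1)$. This module is a direct summand of $\upH^{3}(Y,\Ql)$.

If $Y$ had good reduction, the smooth and proper base change theorems would force inertia to act trivially on its cohomology. \qed

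\begin{cor}\label{c:complex}
There is a smooth proper morphism of complex varieties $X\to\AA^{1}_{\CC}$, whose fibers are rational fourfolds, with the following property. Let $T\to\AA^{1}_{\CC}$ be a nonconstant morphism from a smooth connected curve, with $0$ in its image. Then no projective cover of $X_{\CC(T)}$ extends to a smooth proper scheme over $T$.
\end{cor}
\begin{proof}
Apply Theorem \ref{th:main} with $R=\CC[t]$ and the elliptic curve $y^{2}+xy=x^{3}+t$. Its $j$-invariant has a pole at $t=0$. As above, the local monodromy at a point of $T$ over $0$ has infinite order on $\upH^{3}$ of every projective cover.
\end{proof}

\end{document}
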